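\documentclass[11pt,a4paper]{amsart}
\usepackage{enumerate}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{theorem-main}{Theorem \ref{thm:main}}
\newtheorem*{theorem-three}{Theorem \ref{thm:three}}
\newtheorem*{theorem-constr}{Theorem \ref{thm:constr}}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\depth}{depth}

\begin{document}
\title[Colouring nearly bipartite graphs]{Colouring nearly bipartite graphs and projective quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that every $n$-vertex subgraph of a graph $G$ can be made bipartite by deleting $O(n^\alpha)$ edges, where $0<\alpha<1$. We prove that $G$ has bounded chromatic number, and that for graphs of large odd girth the best possible bound is $\lfloor 1/(1-\alpha)\rfloor+3$. The bound is attained by quadrangulations of real projective spaces. The case $\alpha=1/2$ answers a question of Erd\H os, and the general case locates the threshold in a problem of Erd\H os, Hajnal and Szemer\'edi on graphs of infinite chromatic number. We also show that the threshold for $3$-colourability is of order exactly $\log n$.
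\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Youngs~\cite{You96} proved that a non-bipartite quadrangulation of the projective plane is $4$-chromatic. Kaiser and Stehl\'ik~\cite{KS15} defined quadrangulations of the projective space $P^d$ (see Section~\ref{sec:prelim}), and showed that the non-bipartite ones need at least $d+2$ colours. Such graphs may have only long odd cycles, so that their small subgraphs are bipartite. This paper determines how close to bipartite \emph{all} the subgraphs of a graph of given chromatic number can be. Projective quadrangulations turn out to be the extremal examples.

For a finite graph $H$, let $\tau(H)$ be the least number of edges whose deletion makes $H$ bipartite. For any graph $G$, put
\[
 b_G(n)=\max\{\tau(H): H\subseteq G,\ |V(H)|\le n\}.
\]
Erd\H os, Hajnal and Szemer\'edi~\cite{EHS82} posed the following problem.
\begin{quote}\small
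Let $f(n)\to\infty$. Is there a graph $G$ of infinite chromatic number such that $b_G(n)\le f(n)$ for all $n$?
\end{quote}
The answer is positive for $f(n)=\varepsilon n$, as shown by R\"odl~\cite{Rod82} and by Lov\'asz. Generalising an example of Gallai, Lov\'asz found graphs of chromatic number at least $k$ with
\begin{equation}\label{eq:lovasz}
 b_G(n)=O\bigl(n^{1-1/(k-2)}\bigr)
\end{equation}
(see~\cite{EHS82}). Erd\H os offered a prize for the problem, and pointed out that it was open even for $f(n)=\sqrt n$; see~\cite{Blo}. In 2026, an argument found by an AI system gave a negative answer for some very slowly growing $f$, by showing that $G$ must then be $3$-colourable.\footnote{We quote this result from memory; see~\cite{Blo}. As we recall it, the argument allows $f$ of order $\log n/\log\log n$. No proof below depends on it.} We know of no earlier bound on the chromatic number when $f$ is a power of $n$.

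Our main result gives such a bound for every power below $1$.

\begin{theorem}\label{thm:main}
For every $k\ge5$ there is $c>0$ such that every graph $G$ with $\chi(G)\ge k$ satisfies
\[
 b_G(n)>\frac{c\,n^{1-1/(k-3)}}{\log n}
\]
for some $n\ge2$.
\end{theorem}

For $k=4$ the exponent would be zero, and a different argument gives a logarithmic bound. (All logarithms are to base $2$.)

\begin{theorem}\label{thm:three}
If $b_G(n)\le\frac1{114}\log n$ for all $n\ge2$, then $G$ is $3$-colourable.
\end{theorem}

The exponent in Theorem~\ref{thm:main} is smaller than the one in~\eqref{eq:lovasz}, but it is the right one. The next theorem improves on the graphs of Gallai and Lov\'asz by one colour. It also shows that Theorem~\ref{thm:three} is best possible up to the constant.

\begin{theorem}\label{thm:constr}
For every $d\ge2$ there is a constant $C$ and there are non-bipartite quadrangulations $G$ of $P^d$, of arbitrarily large odd girth, such that for all $n\geq 2$,
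\[
 b_G(n)\le\begin{cases} C\log n&\text{if $d=2$,}\\ C\,n^{1-1/(d-1)}&\text{if $d\ge3$.}\end{cases}
\]
\end{theorem}

Among quadrangulations, these examples are optimal up to a constant factor in every dimension. For $d=2$ this follows from Theorem~\ref{thm:three}. For $d\ge3$ we prove the following.

\begin{theorem}\label{thm:quad}
For every $d\ge3$ there is $c>0$ such that every non-bipartite quadrangulation $G$ of $P^d$ satisfies $b_G(n)>c\,n^{1-1/(d-1)}$ for some $n\ge2$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:constr} together determine the exact number of colours needed for each exponent.

\begin{theorem}\label{thm:exact}
Let $0<\alpha<1$ and $k=\lfloor 1/(1-\alpha)\rfloor+3$.
\begin{enumerate}[\quad(a)]
\item For every $C$ there is $m$ with the following property. If $G$ is a finite graph with $b_G(n)\le Cn^\alpha$ for all $n$, then $G$ can be made $k$-colourable by deleting at most $m$ vertices. If $G$ also has odd girth at least $m$, then $\chi(G)\le k$.
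\item For some $C$, there are $k$-chromatic graphs $G$ of arbitrarily large odd girth with $b_G(n)\le Cn^\alpha$ for all $n$.
\end{enumerate}
\end{theorem}

In particular, the answer to the question of Erd\H os about $\sqrt n$ is negative. More generally, the threshold in the problem of Erd\H os, Hajnal and Szemer\'edi is $n^{1-o(1)}$.

\begin{corollary}\label{cor:infinite}
Let $f$ be a non-negative function. If $f(n)=O(n^{1-\varepsilon})$ for some $\varepsilon>0$, then every graph $G$ with $b_G\le f$ has finite chromatic number, bounded in terms of $f$. If $f(n)\ge n^{1-o(1)}$, then some graph $G$ with $b_G\le f$ has infinite chromatic number.
\end{corollary}

Only the first assertion is new; the second already follows from the examples of Lov\'asz.

The closest classical result is a theorem of Kierstead, Szemer\'edi and Trotter~\cite{KST84}, by which an $n$-vertex graph of chromatic number $d+2$ has an odd cycle of length $O(n^{1/d})$. Our setting has no bound on the number of vertices, so we must work at all scales at once. Passing between scales costs exactly one colour. We use several ideas from elsewhere. As we recall, the 2026 argument also works with nested neighbourhoods of sets that meet all short odd cycles. Lemma~\ref{l:separator} is a discrete form of the minimal separator method of Papasoglu~\cite{Pap20} and Nabutovsky~\cite{Nab22}. The gluing of scales resembles Hurewicz-type theorems in coarse geometry~\cite{BDLM08}, and Lemma~\ref{l:cover} is a standard device (cf.~\cite{CJMST23}). The construction is suggested by the small separators of hyperbolic space~\cite{BST12}, and is analysed by a random hyperplane cut, as in~\cite{GW95}.

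Section~\ref{sec:prelim} collects the definitions and the results we need from~\cite{KS15}. Theorem~\ref{thm:constr} is proved in Section~\ref{sec:constr}. In Section~\ref{sec:cycles} we decompose a graph according to the lengths of its odd cycles, and in Section~\ref{sec:upper} we use the decomposition to prove Theorems~\ref{thm:main} and~\ref{thm:quad}. Section~\ref{sec:three} contains the proof of Theorem~\ref{thm:three}. We deduce Theorem~\ref{thm:exact} and Corollary~\ref{cor:infinite} in Section~\ref{sec:application}, and list two open problems in Section~\ref{sec:conclusion}.

\section{Preliminaries}
\label{sec:prelim}

Graphs are simple. By the theorem of de Bruijn and Erd\H os~\cite{dBE51}, a graph is $k$-colourable if all its finite subgraphs are. We may therefore assume that all graphs are finite, except in Corollary~\ref{cor:infinite}. The \emph{odd girth} of a graph is the length of its shortest odd cycle, and is infinite for a bipartite graph. We write $N[U]$ for the set of vertices at distance at most $1$ from $U$.

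Metrics may take the value $\infty$, and the distance to the empty set is $\infty$. Balls are closed. A set in a metric space is \emph{$r$-chained} if any two of its points are joined by a sequence of its points in which consecutive terms are at distance at most $r$. We use two elementary observations.
\begin{enumerate}[\quad(O1)]
\item If a graph has no odd cycle of length at most $2^m$, where $m\geq1$ is an integer, then every ball of radius less than $2^{m-1}$ induces a bipartite subgraph.
\item Let $H$ be a component of the subgraph induced by the vertices at distance at most $r$ from a set $A$. Then $A\cap V(H)$ is $(2r+1)$-chained, and every vertex of $H$ is at distance at most $r$ from it.
\end{enumerate}

\begin{lemma}\label{l:cover}
If $V(G)=U_1\cup\dots\cup U_m$ and each $G[N[U_i]]$ is bipartite, then $\chi(G)\le m+1$.
\end{lemma}
\begin{proof}
Let $A_i$ be one side of a bipartition of $G[N[U_i]]$. Each $A_i$ is independent. A vertex of $U_i\setminus A_i$ has all its neighbours in $A_i$, so the vertices outside $A_1\cup\dots\cup A_m$ form an independent set as well.
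\end{proof}

Following~\cite{KS15}, consider a triangulation of $P^d$ in which distinct simplices may have the same vertices. A spanning subgraph of its $1$-skeleton is a \emph{quadrangulation} of $P^d$ if it meets each maximal simplex in a complete bipartite graph that spans the simplex and has at least one edge. We obtain quadrangulations from triangulated balls.

\begin{lemma}[{\cite[Lemma~3.2]{KS15}}]\label{l:ball}
Let $K$ be a triangulation of the ball $B^d$ that is antipodally symmetric on the boundary, and in which no simplex contains two antipodal boundary vertices. Let $\gamma:V(K)\to\{\pm1\}$ take opposite values on antipodal boundary vertices, and be non-constant on each $d$-simplex. Take the graph formed by the edges on which $\gamma$ is non-constant, and identify antipodal boundary vertices. The result is a non-bipartite quadrangulation of $P^d$.
\end{lemma}

We view the \emph{box complex} $B(G)$ as the set of all $x\in\RR^{V(G)}$ with $\sum_v|x_v|=1$ that satisfy two conditions:
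\begin{itemize}
\item $u$ and $v$ are adjacent whenever $x_u>0>x_v$;
\item each of the sets $\{v:x_v>0\}$ and $\{v:x_v<0\}$ has a common neighbour.
\end{itemize}
A map $\varphi$ is \emph{odd} if $\varphi(-x)=-\varphi(x)$. The Borsuk--Ulam theorem says that every continuous odd map $S^d\to\RR^d$ has a zero (see~\cite{Mat03}).

\begin{theorem}[{\cite[Theorem~1.1 and its proof]{KS15}}]\label{thm:ks}
If $G$ is a non-bipartite quadrangulation of $P^d$, then there is a continuous odd map $S^d\to B(G)$, and $\chi(G)\ge d+2$.
\end{theorem}

\section{Nearly bipartite quadrangulations}
\label{sec:constr}

We triangulate a ball so that the mesh shrinks exponentially as we move inwards from the boundary. A small subgraph then has a cheap cut along a random hyperplane. For a large subgraph, we can afford to cut along the whole boundary.

\begin{theorem-constr}
For every $d\ge2$ there is a constant $C$ and there are non-bipartite quadrangulations $G$ of $P^d$, of arbitrarily large odd girth, such that for all $n\geq2$ we have $b_G(n)\le C\log n$ if $d=2$, and $b_G(n)\le Cn^{1-1/(d-1)}$ if $d\ge3$.
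\end{theorem-constr}
\begin{proof}
Put $p=d-1$, choose an integer $a\ge1$, and let $A=2^{ap}$. Implicit constants in this proof depend only on $d$.

Let $Q=[-1,1]^d$. Let $\mathcal C_j$ be the set of cubes, of all dimensions, of the grid $2^{-j}\ZZ^d$ that lie in $\partial Q$. Thus $|\mathcal C_j|=O(2^{jp})$. Attach the collar $\partial Q\times[a,A]$ to $Q$ by identifying $\partial Q\times\{A\}$ with $\partial Q$. The result is a $d$-ball $B$ with boundary $\partial Q\times\{a\}$. Divide it into the following cells:
\begin{itemize}
\item the cubes of the grid $2^{-A}\ZZ^d$ that lie in $Q$;
\item the cells $\sigma\times\{j\}$ and $\sigma\times[j,j+1]$, for $a\le j<A$ and $\sigma\in\mathcal C_j$.
\end{itemize}
These form a regular cell complex, in which each cell contains, and is contained in, $O(1)$ cells.

Take the barycentric subdivision. It is symmetric on the boundary. No simplex contains antipodal boundary vertices, since its boundary vertices lie over a single facet of $Q$. Choose signs $\gamma$ for the vertices, opposite on antipodal boundary vertices and arbitrary otherwise. Subdivide each $d$-simplex on which $\gamma$ is constant by one interior vertex of the opposite sign. Call the resulting triangulation $K$. By Lemma~\ref{l:ball}, it gives a non-bipartite quadrangulation $G$ of $P^d$. The maximum degree of $G$ is $O(1)$.

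For each edge $e$ of $G$, fix an edge $\tilde e$ of $K$ from which it arises. Define the \emph{level} $\ell(e)$ as the least $j$ such that $\tilde e$ lies in a cell $\sigma\times[j,j+1]$, and as $A$ if there is no such $j$. For $j<A$, there are $O(2^{jp})$ edges of level $j$.

Define $\Phi:B\to\RR^{d+1}$ by $\Phi(x)=(x,1-\|x\|_\infty)$ on $Q$, and by $\Phi(x,t)=(x,0)$ on the collar. Then $\Phi$ is odd on the boundary, and $\|\Phi\|_2\ge1/2$ everywhere. The ends of $\tilde e$ are mapped to points at distance $O(2^{-\ell(e)})$, which therefore make an angle $O(2^{-\ell(e)})$ at the origin.

Pick a uniformly random unit vector $\xi\in\RR^{d+1}$, and give each vertex $v$ of $K$ the colour $\gamma(v)\sgn\langle\xi,\Phi(v)\rangle$. Antipodal boundary vertices receive the same colour, so this is a $2$-colouring of $V(G)$. An edge $e$ is monochromatic precisely when the hyperplane $\xi^\perp$ separates the images of the ends of $\tilde e$. This has probability $O(2^{-\ell(e)})$. Hence every subgraph $H$ of $G$ satisfies
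\begin{equation}\label{eq:cut}
 \tau(H)=O\Bigl(\sum_{e\in E(H)}2^{-\ell(e)}\Bigr).
\end{equation}
All levels are at least $a$. Applying~\eqref{eq:cut} to an odd cycle, we see that the odd girth of $G$ is $\Omega(2^a)$, which is as large as we please.

Now let $H$ have at most $n$ vertices, and so $O(n)$ edges. Suppose first that $n\le2^A$, and put $J=\lceil(\log n)/p\rceil\le A$. We split the sum in~\eqref{eq:cut} at level $J$ and obtain
\[
 \tau(H)=O\Bigl(\sum_{0\le j<J}2^{j(p-1)}+n2^{-J}\Bigr).
\]
This is $O(\log n)$ if $p=1$, and $O(n^{1-1/p})$ if $p\ge2$.

Suppose next that $n>2^A$. Delete all edges of $G$ incident with the identified boundary vertices. What remains is properly coloured by $\gamma$. Thus $\tau(H)=O(2^{ap})=O(A)=O(\log n)$, which suffices for every $p$.
\end{proof}

\section{Short odd cycles}
\label{sec:cycles}

Given a graph $G$, repeatedly choose a shortest odd cycle and delete its edges, until a bipartite graph remains. The chosen cycles are edge-disjoint, and their lengths are non-decreasing. For $j\in\ZZ$, let $X_j$ be the set of vertices on chosen cycles of length at most $2^j$, and let $G_j$ be obtained from $G$ by deleting the edges of these cycles. Then $X_j\subseteq X_{j+1}$ and $G_{j+1}\subseteq G_j$. For $j\le1$ we have $X_j=\emptyset$ and $G_j=G$.

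\begin{lemma}\label{l:packing}
For every $j$, the following hold.
\begin{enumerate}[\quad(a)]
\item The graph $G_j$ has no odd cycle of length at most $2^j$.
\item Every edge of $G$ that is not in $G_j$ has both ends in $X_j$. Consequently, $\dist_{G_j}(v,X_j)=\dist_G(v,X_j)$ for every vertex $v$.
\item If $X_j\neq\emptyset$, then $|X_j|\le2^j\,b_G(|X_j|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) and the first assertion of (b) are immediate. A shortest path from $v$ to $X_j$ has only one vertex in $X_j$, so it lies in $G_j$. For (c), let $t$ be the number of chosen cycles of length at most $2^j$. Then $|X_j|\le2^jt$ and $t\le\tau(G[X_j])$.
\end{proof}

If $b_G(n)$ is about $n^{1-1/p}$, then (c) bounds $|X_j|$ by about $2^{jp}$. Thus $X_j$ has the size of a $p$-dimensional object at the scale $2^j$, which is the scale below which $G_j$ is bipartite. We shall cut it up using $p$ successive separators, each of which lowers the dimension by one.

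\begin{lemma}\label{l:separator}
Let $P$ be a subset of a finite metric space, and let $r,R>0$. Suppose that every ball of radius $2R$ contains at most $M$ points of $P$. Then there is a set $S\subseteq P$ such that
\begin{enumerate}[\quad(a)]
\item every $r$-chained subset of $P\setminus S$ lies in a ball of radius $2R$;
\item every ball of radius $R$ contains at most $2Mr/R$ points of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $R<r$, take $S=P$. Otherwise, let $S$ be a smallest set satisfying (a); there is one, since $P$ satisfies (a). Fix a point $x$, and write $B(\rho)$ for the ball of radius $\rho$ around $x$. The sets
\[
 P\cap\bigl(B(R+ir)\setminus B(R+(i-1)r)\bigr),\qquad 1\le i\le\lfloor R/r\rfloor,
\]
are disjoint and lie in $B(2R)$. There are at least $R/(2r)$ of them, so one of them, say $W$ with index $i$, has at most $2Mr/R$ points.

Put $S'=(S\setminus B(R))\cup W$. An $r$-chained subset of $P\setminus S'$ misses $W$, so it either lies in $B(R+(i-1)r)$ or misses $B(R+ir)$. In the second case it is a subset of $P\setminus S$. Hence $S'$ satisfies (a). The minimality of $S$ gives $|S\cap B(R)|\le|W|$.
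\end{proof}

The next lemma is the core of the argument. It chooses the separators so that the partitions at consecutive scales are compatible.

\begin{lemma}\label{l:scales}
For every integer $p\ge1$ there is $\eta>0$ with the following property. Let $G$ be a graph and let $G_j$ be as above. For $j\ge1$, let $X_j\subseteq V(G)$ be any sets and $r_j\ge1$ any numbers such that
\[
 r_j\le r_{j+1}\le2r_j\qquad\text{and}\qquad|X_j|\le\eta\,(2^j/r_j)^p.
\]
Then each $X_j$ has a partition into sets $X_j^1,\dots,X_j^p$, possibly empty, such that for all $j\ge1$ and $1\le s\le p$, the vertices at distance at most $r_j$ from $X_j^s\cup X_{j+1}^s$ in $G_{j-1}$ induce a bipartite subgraph of $G_{j-1}$.
\end{lemma}
\begin{proof}
Put $N_j=2^j/r_j$, so that $N_j\le N_{j+1}\le2N_j$. For $1\le s\le p+1$, let $d_{s,j}$ be the distance in $G_{j-p-1+s}$, and let $R_{s,j}=2^{j-p-1-2s}$.

We construct sets $X_j=Y_j^0\supseteq Y_j^1\supseteq\dots\supseteq Y_j^p$, for all $j$ simultaneously. Write $P_{s,j}=Y_j^{s-1}\cup Y_{j+1}^{s-1}$. We maintain the following condition, in which $K_s$ depends only on $s$ and $p$:
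\begin{equation}\label{eq:invariant}
 |P_{s,j}\cap B|\le K_s\,\eta\,N_j^{p+1-s}\quad\text{for every $d_{s,j}$-ball $B$ of radius $2R_{s,j}$.}
\end{equation}
For $s=1$ it holds with $K_1=2^{p+1}$.

Suppose that it holds for some $s\le p$. Apply Lemma~\ref{l:separator} to $P_{s,j}$, with the metric $d_{s,j}$, with $r=3r_j$ and with $R=R_{s,j}$. We obtain a set $S_{s,j}$. Since $r_j/R_{s,j}=2^{p+1+2s}/N_j$, every $d_{s,j}$-ball of radius $R_{s,j}$ contains at most $K_s'\,\eta\,N_j^{p-s}$ points of $S_{s,j}$, where $K_s'=6\cdot2^{p+1+2s}K_s$. Put $S_{s,0}=\emptyset$, and define
\[
 Y_j^s=Y_j^{s-1}\cap(S_{s,j-1}\cup S_{s,j}),\qquad X_j^s=Y_j^{s-1}\setminus Y_j^s.
\]
Then
\begin{align}
 X_j^s\cup X_{j+1}^s&\subseteq P_{s,j}\setminus S_{s,j},\label{eq:avoid}\\
 P_{s+1,j}&\subseteq S_{s,j-1}\cup S_{s,j}\cup S_{s,j+1}.\label{eq:next}
\end{align}
For $i\in\{j-1,j,j+1\}$, we have $d_{s,i}\le d_{s+1,j}$ and $2R_{s+1,j}\le R_{s,i}$. So a $d_{s+1,j}$-ball of radius $2R_{s+1,j}$ lies in a $d_{s,i}$-ball of radius $R_{s,i}$. As $N_i\le2N_j$, inclusion~\eqref{eq:next} gives~\eqref{eq:invariant} for $s+1$, with $K_{s+1}=3\cdot2^pK_s'$.

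Choose $\eta$ smaller than both $1/K_{p+1}$ and $2^{-p(p+3)}$. For $s=p+1$, condition~\eqref{eq:invariant} then says that $P_{p+1,j}$ is empty. Thus $Y_j^p=\emptyset$, and the sets $X_j^1,\dots,X_j^p$ partition $X_j$.

Let $H$ be a component of the subgraph of $G_{j-1}$ described in the lemma, and let $Z=V(H)\cap(X_j^s\cup X_{j+1}^s)$. Put $m=j-p$. Since $Z$ is non-empty, we have $1\le\eta(2N_j)^p$. Hence $N_j>2^{p+2}$, that is, $r_j<2^{m-2}$.

By (O2), the set $Z$ is $3r_j$-chained in $G_{j-1}$, and so also in the metric $d_{s,j}$, which is no larger. By~\eqref{eq:avoid} and Lemma~\ref{l:separator}(a), it lies in a $d_{s,j}$-ball of radius $2R_{s,j}\le2^{m-2}$. Distances in $G_m$ are no larger than $d_{s,j}$, and $G_{j-1}\subseteq G_m$. Therefore $H$ is a subgraph of $G_m$ contained in a ball of $G_m$ of radius $2^{m-2}+r_j<2^{m-1}$. By Lemma~\ref{l:packing}(a) and (O1), it is bipartite.
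\end{proof}

\section{An upper bound on the chromatic number}
\label{sec:upper}

We divide the graph into bands, one for each scale. Lemma~\ref{l:scales} covers the bands by $p$ classes, each of which is bipartite on any two consecutive bands. We then interrupt each class once in every band, and collect the removed slices into one further class.

\begin{theorem-main}
For every $k\ge5$ there is $c>0$ such that every graph $G$ with $\chi(G)\ge k$ satisfies $b_G(n)>c\,n^{1-1/(k-3)}/\log n$ for some $n\ge2$.
\end{theorem-main}
\begin{proof}
Put $p=k-3\ge2$, and suppose that $b_G(n)\le c\,n^{1-1/p}/\log n$ for all $n\ge2$. We show that $\chi(G)\le p+2$ if $c$ is small enough. We may assume that $G$ is connected and not bipartite. Let $G_j$ and $X_j$ be as in Lemma~\ref{l:packing}. Put $T=6p$ and $r_j=(T+1)j$.

We first check the hypothesis of Lemma~\ref{l:scales}, namely
\begin{equation}\label{eq:size}
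 |X_j|\le\eta'(2^j/j)^p,\qquad\text{where }\eta'=\eta/(T+1)^p.
\end{equation}
Suppose that $n=|X_j|>0$. Lemma~\ref{l:packing}(c) gives $n^{1/p}\log n\le c2^j$. In particular, $2^j\ge1/c$. Since $p\ge2$, a small enough $c$ ensures that $2^j\le\eta'(2^j/j)^p$, which proves~\eqref{eq:size} when $n\le2^j$. When $n>2^j$, we have $\log n>j$ and so $n\le(c2^j/j)^p$. This proves~\eqref{eq:size} provided that $c^p\le\eta'$. Let $X_j^s$ be the sets given by Lemma~\ref{l:scales}.

Define the \emph{height} of a vertex by
\[
 h(v)=\min_i\bigl(Ti+\dist_G(v,X_i)\bigr).
\]
It is an integer, it is at least $2T$, and it changes by at most $1$ along an edge. Let $V_j$ be the set of vertices with $Tj\le h(v)<T(j+1)$.

For $v\in V_j$, the minimum is attained at some $i$ with $2\le i\le j$. Hence $\dist_G(v,X_j)\le T(j-1)$, and by Lemma~\ref{l:packing}(b) the same holds in $G_j$. So $V_j$ is covered by the sets
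\[
 W_j^s=\{v\in V_j:\dist_{G_j}(v,X_j^s)\le T(j-1)\},\qquad1\le s\le p.
\]

We claim that for all $j\ge1$ and all $s$,
\begin{equation}\label{eq:window}
 G\bigl[N[W_j^s\cup W_{j+1}^s]\bigr]\text{ is bipartite.}
\end{equation}
Every vertex of this subgraph has height at least $Tj-1$, while the vertices of $X_{j-1}$ have height at most $T(j-1)$. By Lemma~\ref{l:packing}(b), all the edges of the subgraph belong to $G_{j-1}$. Its vertices are therefore at distance at most $Tj+1\le r_j$ from $X_j^s\cup X_{j+1}^s$ in $G_{j-1}$. So~\eqref{eq:window} follows from Lemma~\ref{l:scales}.

For $j\ge1$ and $1\le s\le p$, let $I_{j,s}$ consist of the three integers
\[
 Tj+6s-6,\qquad Tj+6s-5,\qquad Tj+6s-4.
\]
They lie in $[Tj,T(j+1))$, and elements of distinct sets $I_{j,s}$ differ by at least $4$. Define
\begin{equation}\label{eq:classes}
\begin{aligned}
 U_0&=\bigcup_{j,s}\bigl(W_j^s\cap h^{-1}(I_{j,s})\bigr),\\
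 U_s&=\bigcup_j\bigl(W_j^s\setminus h^{-1}(I_{j,s})\bigr)\qquad(1\le s\le p).
\end{aligned}
\end{equation}
These $p+1$ sets cover $V(G)$.

A $3$-chained subset of $U_0$ has all its heights in a single set $I_{j,s}$, so it lies in $W_j^s$. For $s\ge1$, the heights of a $3$-chained subset of $U_s$ avoid every $I_{j,s}$ and cannot jump over any of them. They therefore lie between $I_{j,s}$ and $I_{j+1,s}$ for some $j$, and the subset lies in $W_j^s\cup W_{j+1}^s$. By (O2) and~\eqref{eq:window}, every component of $G[N[U_s]]$ is bipartite, for $0\le s\le p$. Lemma~\ref{l:cover} now gives $\chi(G)\le p+2$.
\end{proof}

The logarithm arises because each band must be $T$ layers thick, so that the $j$-th band may be at distance of order $j$ from $X_j$. In the box complex the bands can be arbitrarily thin, and the loss disappears.

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Put $p=d-1$, take $\eta$ from Lemma~\ref{l:scales}, and let $c=\eta^{1/p}/4$. Suppose that $b_G(n)\le c\,n^{1-1/p}$ for all $n\ge2$. We construct a continuous odd map $B(G)\to\RR^d$ without zeros. By Theorem~\ref{thm:ks}, this contradicts the Borsuk--Ulam theorem.

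Lemma~\ref{l:packing}(c) gives $|X_j|\le\eta(2^j/4)^p$. Choose $J\ge2$ with $|V(G)|\le\eta(2^J/4)^p$, and replace $X_j$ by $V(G)$ for all $j\ge J$. Lemma~\ref{l:packing}(b) remains true. Apply Lemma~\ref{l:scales} with $r_j=4$.

For $x\in B(G)$, put $\mu_j(x)=\sum_{v\in X_j}|x_v|$. Extend this to a function $\mu_t(x)$ of a real variable $t\ge1$ by linear interpolation. The function $t\mapsto\mu_t(x)-1/t$ is strictly increasing, negative at $1$ and positive at $J$. Its unique zero $h(x)$ depends continuously on $x$, and $h(-x)=h(x)$. Let $V_j=h^{-1}([j-1,j])$. For $x\in V_j$ we have $\mu_j(x)>0$ and $\mu_{j-1}(x)<1$. So the support of $x$ meets $X_j$ and is not contained in $X_{j-1}$.

Let $W_j^s$ consist of those $x\in V_j$ for which the maximum of $|x_y|$ over $y\notin X_{j-1}$ is attained at some vertex $y$ with $\dist_{G_j}(y,X_j^s)\le2$. This set is closed and symmetric. Any two vertices in the support of a point are at distance at most $2$ in $G$. Hence, by Lemma~\ref{l:packing}(b), the sets $W_j^1,\dots,W_j^p$ cover $V_j$.

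We claim that there is a continuous odd map $W_j^s\cup W_{j+1}^s\to\{\pm1\}$. Let $L$ be the bipartite subgraph of $G_{j-1}$ given by Lemma~\ref{l:scales} for $j$ and $s$, and let $\beta$ be a proper colouring of $L$ with colours $\pm1$. Take $x\in W_j^s\cup W_{j+1}^s$. Some vertex $y_0\in\supp x\setminus X_{j-1}$ is at distance at most $2$ from $X_j^s\cup X_{j+1}^s$ in $G_{j-1}$. Let $y$ be any other vertex of $\supp x\setminus X_{j-1}$. All the edges of $G$ at $y_0$ and at $y$ belong to $G_{j-1}$. If $x_y$ and $x_{y_0}$ have opposite signs, then $y$ and $y_0$ are adjacent in $L$. Otherwise they have a common neighbour in $L$. Therefore $\beta(y)\sgn x_y$ does not depend on the choice of $y\in\supp x\setminus X_{j-1}$. This value is a locally constant odd function of $x$, which proves the claim.

For each $j$, choose pairwise disjoint closed intervals $I_{j,1},\dots,I_{j,p}$ of positive length inside $(j-1,j)$. Define $U_0,\dots,U_p$ by~\eqref{eq:classes}, except that in the definition of $U_s$ for $s\ge1$ we remove only the preimage of the interior of $I_{j,s}$. These sets cover $B(G)$. As before, each of them is a finite disjoint union of closed symmetric sets, each contained in some $W_j^s\cup W_{j+1}^s$. So each $U_i$ has a continuous odd map to $\{\pm1\}$. Extend it to a continuous function $g_i:B(G)\to\RR$ by Tietze's theorem, and put $f_i(x)=g_i(x)-g_i(-x)$. Then $(f_0,\dots,f_p)$ is a continuous odd map $B(G)\to\RR^d$ without zeros.
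\end{proof}

\section{Three colours}
\label{sec:three}

To prove Theorem~\ref{thm:three}, we need to know that the value of $\tau$ in a graph of small radius is already attained on a subgraph of singly exponential size. The degrees may be arbitrarily large.

\begin{lemma}\label{l:witness}
Let $D$ be a set of $t\ge1$ edges of a graph $H$ such that $H-D$ is bipartite, and let $X$ be the set of their ends. If every vertex of $H$ is at distance at most $R$ from $X$, where $R$ is an integer, then $\tau(H)\le b_H(2^{R+5t})$.
\end{lemma}
\begin{proof}
Fix a proper $2$-colouring of $H'=H-D$. Every $2$-colouring of a subgraph $F\supseteq D$ of $H$ is obtained from it by switching the colours on some set $S$. The monochromatic edges are then the edges of $F-D$ that leave $S$, together with some edges of $D$. The number $m(Y)$ of the latter depends only on $Y=S\cap X$. Thus
\[
 \tau(F)=\min_{Y\subseteq X}\bigl(m(Y)+\lambda_F(Y)\bigr),
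\]
where $\lambda_F(Y)$ is the least size of an edge cut of $F-D$ separating $Y$ from $X\setminus Y$.

For each $Y\subseteq X$ we shall find a set $S_Y\supseteq X$ of at most $2t\cdot3^t2^R$ vertices such that
\[
 \lambda_{H[S_Y]}(Y)\ge\min\{t,\lambda_H(Y)\}.
\]
This suffices. Indeed, the subgraph $F$ induced by the union of the sets $S_Y$ satisfies $\tau(F)\ge\min\{t,\tau(H)\}=\tau(H)$, and it has at most $4^t\cdot2t\cdot3^t2^R\le2^{R+5t}$ vertices.

Take a breadth-first spanning forest of $H'$ whose roots are the vertices of $X$. Its depth is at most $R$. Give a vertex $v$ the weight $2^{-\depth(v)}$, and write $w(S)$ for the total weight of a set $S$. Give every edge of $H'$ capacity $1$ in each direction.

We construct sets $X=S_0\subseteq S_1\subseteq\cdots$, each closed under taking parents, such that $w(S_i)\le2t\cdot3^i$ and $H'[S_i]$ carries an integral flow of value $i$ from $Y$ to $X\setminus Y$. Suppose that $S_i$ has been constructed and that $i<\lambda_H(Y)$. By the max-flow min-cut theorem, the flow has an augmenting path in $H'$.

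Delete from the forest all edges with both ends in $S_i$. What remains is a family of trees, each containing exactly one vertex of $S_i$, namely its root. Their edges carry no flow. Choose an augmenting path $P$ with as few edges outside these trees as possible. If $P$ meets one of the trees, it does so in a subpath. Otherwise we could replace the part of $P$ between its first and last vertices in that tree by a path in the tree.

Let $S_{i+1}$ consist of $S_i$, the vertices of $P$, and all their ancestors. In the tree with root $u$, the new vertices lie on at most two paths descending from $u$. Their total weight is therefore at most twice the weight of $u$. Hence $w(S_{i+1})\le3w(S_i)$, and the augmented flow lies in $H'[S_{i+1}]$.

We stop at $i=\min\{t,\lambda_H(Y)\}$ and put $S_Y=S_i$. Every vertex has weight at least $2^{-R}$, so $|S_Y|\le2t\cdot3^t2^R$.
\end{proof}

\begin{theorem-three}
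If $b_G(n)\le\frac1{114}\log n$ for all $n\ge2$, then $G$ is $3$-colourable.
\end{theorem-three}
\begin{proof}
We prove the following statement for all subgraphs $H$ of $G$, by induction on $t=\tau(H)$:
\begin{quote}
$H$ has a proper colouring with colours $1,2,3$ in which the vertices of colour $3$ are covered by at most $4t$ balls of $H$, whose radii are integers with sum at most $24t$.
\end{quote}
The case $t=0$ is trivial. Let $t\ge1$, let $D$ be a set of $t$ edges such that $H-D$ is bipartite, and let $X$ be the set of their ends. Let $\varphi$ be a proper colouring of $H-D$ with colours $1,2$.

Let $H_1$ be the subgraph of $H$ induced by the vertices at distance at most $52t$ from $X$. By Lemma~\ref{l:witness},
\[
 \tau(H_1)\le b_G(2^{57t})\le t/2.
\]
By induction, $H_1$ has a proper $3$-colouring $\psi$ whose third colour class is covered by at most $2t$ balls with sum of radii at most $12t$. Replace them by the balls of $H$ with the same centres and radii, and add a ball of radius $0$ at each vertex of $X$. Let $Z_0$ be the union of these at most $4t$ balls, and put $\delta(v)=\dist_H(v,Z_0)$.

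Now increase every radius by $3$. The new radii have sum at most $24t$, and the enlarged balls cover exactly the vertices with $\delta\le3$. Let $Z$ be the union of the vertex sets of those components of $H[\{v:\delta(v)\le3\}]$ that meet $X$. Each vertex of $Z$ is joined to $X$ by a chain of distinct enlarged balls, in which consecutive balls meet or are joined by an edge. Its distance from $X$ is therefore at most $2\cdot24t+4t=52t$. So $Z\subseteq V(H_1)$, and $\psi$ is defined on $Z$.

Put
\[
 J=\{v\in Z:\delta(v)\in\{2,3\},\ \psi(v)=1,\ \varphi(v)=2\}.
\]
Give the vertices of $J$ colour $3$. Colour the set $Z'=\{v\in Z\setminus J:\delta(v)\le2\}$ by $\psi$, and colour all remaining vertices by $\varphi$. The vertices of colour $3$ lie in the enlarged balls, so it remains to check that the colouring is proper.

The set $J$ is independent, because $\psi$ is constant on it. It has no neighbour $v$ with $\psi(v)=3$, because such vertices lie in $Z_0$. The colouring is clearly proper on $Z'$. It is proper on the remaining vertices, since $X\subseteq Z'$.

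Finally, let $uv$ be an edge with $u\in Z'$ and $v\notin Z'\cup J$. Then $v\in Z$, $\delta(v)=3$ and $\delta(u)=2$. Both $\varphi$ and $\psi$ colour this edge properly with colours $1,2$. Suppose that $\psi(u)=\varphi(v)$. If the common value is $1$, then $u\in J$, and if it is $2$, then $v\in J$. Both are impossible.
\end{proof}

\section{Application to graphs of infinite chromatic number}
\label{sec:application}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
(a) Put $p=k-2\ge2$, so that $\alpha<1-1/p$. Let $c$ be the constant of Theorem~\ref{thm:main} for chromatic number $k+1$. Choose $j\geq1$ such that $Cn^\alpha\le c\,n^{1-1/p}/\log n$ for all $n>2^j$.

If $G$ has no odd cycle of length at most $2^j$, then $b_G(n)=0$ for $n\le2^j$, and Theorem~\ref{thm:main} gives $\chi(G)\le k$. In general, this argument applies to $G-X_j$, by Lemma~\ref{l:packing}(a). By Lemma~\ref{l:packing}(c), we have $|X_j|\le(C2^j)^{1/(1-\alpha)}$. Any $m$ that exceeds both this number and $2^j$ has the required property.

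(b) Put $d=k-2\ge2$, so that $1-1/(d-1)\le\alpha$. The graphs of Theorem~\ref{thm:constr} satisfy $b_G(n)=O(n^\alpha)$. Their chromatic number is at least $k$ by Theorem~\ref{thm:ks}. By (a), it equals $k$ when the odd girth is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Suppose that $f(n)=O(n^{1-\varepsilon})$, where we may assume that $\varepsilon<1$. By Theorem~\ref{thm:exact}(a), the chromatic numbers of the finite subgraphs of $G$ are bounded in terms of $f$. By the theorem of de Bruijn and Erd\H os, the same bound holds for $G$.

Now suppose that $f(n)\ge n^{1-o(1)}$. For $d\ge3$, let $C_d$ be the constant of Theorem~\ref{thm:constr}, and choose $g_d$ such that $C_d\,n^{1-1/(d-1)}\le2^{-d}f(n)$ for all $n\ge g_d$. Let $H_d$ be a graph from that theorem with odd girth at least $g_d$. Then $b_{H_d}(n)\le2^{-d}f(n)$ for all $n$. The disjoint union $G$ of the graphs $H_d$ has infinite chromatic number, and $b_G\le\sum_d b_{H_d}\le f$.
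\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have found the optimal exponent for every chromatic number. We have found the optimal order of magnitude for $4$-chromatic graphs, and for quadrangulations in every dimension. For general graphs of chromatic number $k\ge5$, a logarithmic gap remains between Theorems~\ref{thm:main} and~\ref{thm:constr}.

\begin{problem}
Does Theorem~\ref{thm:main} hold without the factor $\log n$?
\end{problem}

The proof of Theorem~\ref{thm:quad} uses only the odd map from $S^d$ to the box complex. Any family of graphs giving a negative answer would therefore have to be highly chromatic for a reason that the Borsuk--Ulam theorem, applied in this way, does not detect.

Kaiser and Stehl\'ik showed that a geometric fineness condition forces a non-bipartite quadrangulation of $P^d$ to be exactly $(d+2)$-chromatic. They asked whether a condition on the odd girth would do instead~\cite[Proposition~5.2 and Problem~7.3]{KS15}. Theorem~\ref{thm:exact}(a) provides a purely combinatorial condition: large odd girth suffices whenever $b_G(n)=O(n^\alpha)$ for some $\alpha<1-1/d$. The range of exponents from $1-1/(d-1)$ up to $1-1/d$ thus contains quadrangulations of $P^d$, all of which have the minimum possible chromatic number once their odd girth is large.

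Finally, Corollary~\ref{cor:infinite} does not cover functions $f$ for which $\log f(n)/\log n$ has upper limit $1$ and lower limit less than $1$.

\begin{problem}
For which non-decreasing functions $f$ of this kind is there a graph $G$ of infinite chromatic number with $b_G\le f$?
\end{problem}

\end{document}
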